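\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Stability and instability of three-dimensional Gross--Pitaevskii traveling waves without a non-degeneracy assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lin, Wang and Zeng showed that the sign of $dP/dc$ decides the stability of least action traveling waves of nonlinear Schr\"odinger equations in $\R^3$ with nonzero condition at infinity, provided the waves are non-degenerate. We obtain three results without this hypothesis. First, a negative sign implies orbital instability, and a positive sign implies stability of the set of least action waves. For the Gross--Pitaevskii equation this criterion applies to every such wave outside a discrete set of speeds. Second, at every small speed the least action Gross--Pitaevskii wave is a single vortex ring, and it is unique, non-degenerate and orbitally stable. Third, at every speed close to the speed of sound, all least action Gross--Pitaevskii waves are linearly and orbitally unstable. This proves the stability conjecture of Jones, Putterman and Roberts at both ends of the subsonic interval.
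\end{abstract}

\section{Introduction}

We are concerned with the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\p_tu+\Delta u+F(|u|^2)u=0,\qquad (t,x)\in\R\times\R^3,
\end{equation}
with $u\to1$ at infinity, and above all with the Gross--Pitaevskii equation (GP), for which $F(s)=1-s$. Write $x=(x_1,x_\perp)$ and $V(s)=\int_s^1F$. The energy is $E=A+K+W$, where
\[
A(u)=\frac12\int|\nabla_\perp u|^2,\qquad K(u)=\frac12\int|\p_1u|^2,\qquad W(u)=\frac12\int V(|u|^2).
\]
It is defined on the energy space $X_0=\{u: u-1\in\dot H^1,\ |u|^2-1\in L^2\}$. The momentum $P(u)=\frac12\int\ip{i\p_1u}{u-1}$ extends continuously from $1+H^1$ to $X_0$.

A traveling wave $u=U(x-cte_1)$ is a critical point of $E_c=E+cP$, that is,
\begin{equation}\label{tw}
-ic\p_1U+\Delta U+F(|U|^2)U=0.
\end{equation}
Put $B_c=K+W+cP$, so that $E_c=A+B_c$. Mari\c s \cite{M13} proved that for each $c\in(0,\sqrt2)$ the infimum
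\begin{equation}\label{dc}
d(c)=\inf\{A(u):u\in X_0,\ u\not\equiv1,\ B_c(u)=0\}
\end{equation}
is attained by a solution of \eqref{tw}. We call such solutions \emph{ground states} and denote their set by $\G_c$. They are the nonconstant waves of speed $c$ with least action $E_c$.

On the basis of numerical work on (GP), Jones, Putterman and Roberts \cite{JR,JPR} predicted a stable lower branch and an unstable upper branch of waves; see also \cite{BR}. The lower branch starts from large vortex rings at $c=0$ and has $dP/dc>0$. The upper branch ends at the sound speed $\sqrt2$ and has $dP/dc<0$.

Lin, Wang and Zeng \cite{LWZ} proved this sign criterion for ground states whose Hessian $L=E_c''(U)$ satisfies
\begin{equation}\label{ndg}
\ker L=\operatorname{span}\{\p_1U,\p_2U,\p_3U\},
\end{equation}
or the cylindrically symmetric version of this condition. The linear theory was generalized in \cite{LZ}, and invariant manifolds in the energy space were constructed in \cite{JLZ}. To our knowledge, \eqref{ndg} has not been verified for any three-dimensional wave of (GP). Chiron and Mari\c s \cite{CM17} proved that the \emph{set} of energy minimizers at fixed momentum is stable. They left open the uniqueness of these minimizers, the stability of a single wave, and which speeds occur. The instability of the upper branch is stated as an open problem in \cite{M13,CM17}.

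Slow vortex rings were constructed in \cite{BOS,Ch,AHLW}, and the convergence of transonic ground states to those of the KP-I equation was proved in \cite{CM14}. In two dimensions, Chiron and Pacherie \cite{CP1,CP2} obtained coercivity and uniqueness for the slow vortex pair. Existence at every subsonic speed in the plane is a recent result of \cite{GLQW}.

A set $S\subset X_0$ is \emph{stable} if solutions starting close enough to $S$ stay within any prescribed distance of $S$. A wave is \emph{orbitally stable} if its orbit under translations is stable. For general $F$ we use the hypotheses (F1), (F2) of \cite{LWZ}, and we state explicitly what is needed from the Cauchy problem.
\begin{itemize}
\item[(F1)] $F\in C^0[0,\infty)\cap C^1(0,\infty)$ is $C^2$ near $1$, with $F(1)=0$ and $F'(1)=-1$.
\item[(F2)] $|F'(s)|\le C(1+s^{p_1-1}+s^{p_0-1})$ for some $0<p_1\le1\le p_0<2$.
\item[(F3)] Data in $X_0$ give global solutions in $C(\R,X_0)$ which conserve $E$ and $P$.
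\end{itemize}
All three hold for (GP); see \cite{Ge} and \cite[Lemma 2.2]{LWZ}.

\begin{mainthm}\label{main1}
Assume (F1)--(F3). Let $U_c$ be a $C^1$ family of traveling waves defined near $c_0\in(0,\sqrt2)$, with $U_{c_0}\in\G_{c_0}$.
\begin{itemize}
\item If $\frac{d}{dc}P(U_c)<0$ at $c_0$, then $U_{c_0}$ is orbitally unstable.
\item If $\frac{d}{dc}P(U_c)>0$ at $c_0$ and the family consists of ground states, then $\G_{c_0}$ is stable. If the orbit of $U_{c_0}$ is isolated in $\G_{c_0}$, then $U_{c_0}$ is orbitally stable.
\end{itemize}
\end{mainthm}

\begin{mainthm}\label{main2}
For (GP) there are speeds $0<c_1<c_2<\sqrt2$ and a set $\Sigma\subset[c_1,\sqrt2)$, with no accumulation point below $\sqrt2$, such that the following hold.
\begin{itemize}
\item[(a)] If $0<c<c_1$, the ground state $U_c$ is unique up to translation. It satisfies \eqref{ndg}, depends analytically on $c$, has $\frac{d}{dc}P(U_c)>0$, and is orbitally stable.
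\item[(b)] If $c_2<c<\sqrt2$, every ground state is orbitally unstable. Its linearized equation has a positive eigenvalue, and it has one-dimensional stable and unstable manifolds.
\item[(c)] If $c\notin\Sigma$, every element of $\G_c$ lies on an analytic family of ground states, and all elements have the same momentum $p(c)$. The set $\G_c$ is stable if $p'(c)>0$. Each of its elements is orbitally unstable if $p'(c)<0$.
\end{itemize}
\end{mainthm}

\begin{remark}
We do not prove the whole conjecture of \cite{JPR}, which asserts a single branch with a single change of stability. On $[c_1,c_2]$ we obtain the criterion (c), with finitely many exceptional speeds, but we do not determine the sign of $p'$. Stability in that range is proved for the set $\G_c$. See Section \ref{s:last}.
\end{remark}

Let us describe the proofs. For Main Theorem \ref{main1} we replace spectral information by the nonlinear inequality $E_c\ge d(c)$ on $\{B_c=0\}$. The methods are those of Shatah \cite{Sh} for stability, and of Shatah--Strauss \cite{ShSt} and Ohta \cite{Oh} for instability. The families in (c) exist because the (GP) functional is a polynomial, which makes the set of ground states subanalytic.

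For (a), we first show that a slow ground state has exactly one vortex in the meridian half-plane. The main difficulty is to exclude small rings near the axis, whose energy is invisible at leading order. An identity on lines parallel to the axis does this. Non-degeneracy and uniqueness then follow without an asymptotic expansion of the wave. The reason is that \eqref{dc} is invariant under dilations of $x_\perp$, and this exact invariance accounts for the radial motion of the vortex.

For (b), the difficulty is that the limiting KP-I ground state is not known to be non-degenerate either. We show that its Fourier transform is positive, using the idea of Fourier rearrangement \cite{LS}. It follows that the odd part of its kernel consists of translations. The even part may be larger, but it is symplectically orthogonal to the scaling direction that causes the instability of KP-I waves in \cite{dBS96}. This is enough to apply the index theorem of \cite{LZ}.

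Section \ref{s:pre} collects facts on ground states. Section \ref{s:crit} proves Main Theorem \ref{main1} and part (c). Sections \ref{s:slow} and \ref{s:fast} prove (a) and (b). The lemma on KP-I is proved in the Appendix.

We use the following notation. The symbol $\ip{\cdot}{\cdot}$ denotes the real scalar product on $\mathbf C$, or its integral when it pairs two functions. The space $\dot H^1$ is taken inside $L^6$, and the distance on $X_0$ is $\|\nabla(u-v)\|_2+\||u|^2-|v|^2\|_2$. We let $X_1=H^1\times\dot H^1$, with $(\phi_1,\phi_2)$ identified with $\phi_1+i\phi_2$. A function is \emph{symmetric} if it depends only on $x_1$ and $r=|x_\perp|$, and $X_1^s$ is the symmetric subspace of $X_1$. Results of \cite{LWZ,CM14} are numbered as in the arXiv versions.

\section{Ground states and the energy-momentum functional}\label{s:pre}

\subsection{The minimization problem}

Let $\chi\in C_c^\infty$ be radial and equal to $1$ near $0$. G\'erard's map
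\[
\psi(w)=1+w_1-\chi(D)(w_2^2/2)+iw_2
\]
is a locally bi-Lipschitz bijection from $X_1$ onto $X_0$ \cite{Ge}. Smoothness on $X_0$ always refers to this chart. The functionals $A,K,W,P$ are $C^2$, and for (GP) they are continuous polynomials \cite[Lemmas 2.2, 2.3, 2.12]{LWZ}. For $\phi\in H^1$,
\[
\psi(w)+\phi=\psi\big(w_1+\phi_1+\chi(D)(w_2\phi_2+\phi_2^2/2),\ w_2+\phi_2\big).
\]
Thus $(u,\phi)\mapsto u+\phi$ is smooth on $X_0\times H^1$. The formula also shows that the directions $\phi\in C_c^\infty$ are dense in each tangent space: approximate the second component first.

We quote three facts, valid under (F1), (F2). Put
\[
\mathcal D(u)=\int|\p_1u|^2+\min\{1,(1-|u|^2)^2\}.
\]
By Sobolev's inequality, sets on which $A+\mathcal D$ is bounded are bounded in $X_0$.
\begin{itemize}
\item[(M1)] \cite{M08,M13} Every finite energy solution of \eqref{tw} satisfies $\nabla U\in H^1$ and
\begin{equation}\label{poh}
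B_c(U)=0,\qquad K(U)=A(U)+W(U).
\end{equation}
We have $d(c)>0$. The minimizers of \eqref{dc} are the functions $U(x_1,x_\perp/\sigma)$ with $U\in\G_c$ and $\sigma>0$. They are symmetric after a translation.
\item[(M2)] \cite[Theorem 6.2]{M13} Suppose that $\mathcal D(u_n)$ is bounded above and away from zero, $B_c(u_n)\to0$, and $\limsup A(u_n)\le d(c)$. Then, after translations, a subsequence converges in $X_0$ to a minimizer of \eqref{dc}. (The normalization used in \cite{M13} is reached by a dilation of $x_\perp$.)
\item[(M3)] \cite[Proposition 10]{CM14} Ground states have $P<0$, and $d$ is decreasing. If $c<c'$, $U\in\G_c$ and $U'\in\G_{c'}$, then
\[
\frac{K(U)W(U)}{P(U)^2}\le\frac{K(U')W(U')}{P(U')^2}.
\]
\end{itemize}
The last inequality is stated in \cite{CM14} for $c^2-A^2/P^2$, which equals $4KW/P^2$ by \eqref{poh}.

\begin{lemma}\label{l:d}
(i) If $B_c(u)<0$, then $A(u)>d(c)$.

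(ii) If $U\in\G_c$, then $d(c')\le d(c)+(c'-c)P(U)+O(|c'-c|^2)$. In particular $P(U)=d'(c)$ whenever $d'(c)$ exists.

(iii) If $c_n\to c\in(0,\sqrt2)$ and $U_n\in\G_{c_n}$, then after translations a subsequence converges in $X_0$ to an element of $\G_c$.
\end{lemma}

\begin{proof}
For $u_\lambda=u(x_1/\lambda,x_\perp)$ we have
\[
A(u_\lambda)=\lambda A(u),\qquad B_{c'}(u_\lambda)=K(u)/\lambda+\lambda W(u)+c'P(u).
\]
In case (i), $B_c(u_\lambda)$ vanishes for some $\lambda<1$. In case (ii), \eqref{poh} and the implicit function theorem give a zero $\lambda=1+(c'-c)P/A+O(|c'-c|^2)$. Both claims follow from \eqref{dc}.

For (iii), choose $\sigma_n$ so that $v_n=U_n(x_1,x_\perp/\sigma_n)$ has $\mathcal D(v_n)=1$. By (ii), $\limsup A(v_n)\le d(c)$. Hence $P(v_n)$ is bounded and $B_c(v_n)=(c-c_n)P(v_n)\to0$. By (M1) and (M2), we may assume that $v_n\to v=U(x_1,x_\perp/\sigma)$ with $U\in\G_c$. The equations read $B_{c_n}'(v_n)=\sigma_n^2\Delta_\perp v_n$ and $B_c'(v)=\sigma^2\Delta_\perp v$. Since $\Delta_\perp v\ne0$, we get $\sigma_n\to\sigma$, and so $U_n\to U$.
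\end{proof}

\subsection{The second variation}

Let $U\in\G_c$ be symmetric, and write $q(\phi)=\ip{L\phi}{\phi}$ for the Hessian of $E_c$ at $U$. Since $B_c'(U)=\Delta_\perp U\neq0$ and $U$ minimizes $E_c$ on $\{B_c=0\}$,
\begin{equation}\label{cons}
q\ge0\quad\text{on }\ker B_c'(U).
\end{equation}
Let $\vartheta$ be the polar angle of $x_\perp$. For symmetric $\phi$ and $m\ge1$,
\begin{equation}\label{modes}
2q(\phi\cos m\vartheta)=2q(\phi\sin m\vartheta)=q(\phi)+m^2\|\phi/r\|_2^2.
\end{equation}
Applying this to $\p_2U=\p_rU\cos\vartheta$ gives $q(\p_rU)<0$. Thus $q$ has Morse index one, as in \cite[Lemmas 2.6--2.8]{LWZ}.

In the rest of this section the equation is (GP), and $\eta=1-|U|^2$. The wave and each of its derivatives are bounded uniformly in $c$ \cite{BGS}. For a fixed wave, $U-1=O(|x|^{-2})$ and $|\eta|+|\nabla U|=O(|x|^{-3})$ \cite{Gr04}. Interior estimates for $L\nabla U=0$ extend the last bound to higher derivatives. The tangent space at $U$ is then $X_1$, and $L:X_1\to X_1^*$ is a compact perturbation of a coercive operator \cite[Section 2.2 and Lemmas 2.5, 2.9]{LWZ}.

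\begin{lemma}\label{l:modes}
$\ker L=(\ker L\cap X_1^s)\oplus\operatorname{span}\{\p_2U,\p_3U\}$.
\end{lemma}

\begin{proof}
The kernel is spanned by functions $\phi\cos m\vartheta$ and $\phi\sin m\vartheta$. If some $m\ge2$ occurred, then by \eqref{modes} the form $q$ would be negative on the plane spanned by $\phi\cos\vartheta$ and $\phi\sin\vartheta$. For $m=1$, \eqref{modes} shows that $q$ is negative definite on the space of profiles $\phi$ that occur. This space is therefore spanned by $\p_rU$.
\end{proof}

It will be useful to separate a phase from the perturbation. For real $G\in\dot H^1$ and bounded $u\in1+H^1$,
\begin{equation}\label{gauge}
E_c(e^{iG}u)=E_c(u)+\int\frac12|u|^2|\nabla G|^2+\ip{iu}{\nabla u}\cdot\nabla G+\frac c2(1-|u|^2)\p_1G.
\end{equation}
This is a direct computation for $G\in C_c^\infty$, and it extends by density. Take $u=U+h$ and expand to second order. For $h\in H^1$ we obtain $q(h+iGU)=\int\mathfrak q$, where
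\begin{equation}\label{dens}
\begin{split}
\mathfrak q={}&|\nabla h+iU\nabla G|^2-\eta|h|^2+2\ip Uh^2+c\ip{i\p_1h}{h}\\
&+2\ip{ih}{\nabla U}\cdot\nabla G-2c\ip Uh\p_1G.
\end{split}
\end{equation}
On an open set where $U=\varrho e^{i\theta}\ne0$ and $h=fe^{i\theta}$ with $f$ real, this becomes
\begin{equation}\label{polar}
\begin{split}
\mathfrak q={}&|\nabla f|^2+|\varrho\nabla G+f(2\nabla\theta-ce_1)|^2\\
&+\big[2-c^2+3(\varrho^2-1+c\p_1\theta-|\nabla\theta|^2)\big]f^2.
\end{split}
\end{equation}
Similarly,
\begin{equation}\label{first}
\begin{split}
P'(U)(h+iGU)&=\int\ip{i\p_1U}{h}+\tfrac12\eta\,\p_1G,\\
A'(U)(h+iGU)&=\int\ip{\nabla_\perp U}{\nabla_\perp h}+\ip{iU}{\nabla_\perp U}\cdot\nabla_\perp G.
\end{split}
\end{equation}

\section{The stability criterion without non-degeneracy}\label{s:crit}

\subsection{Stability and instability}

In this subsection $F$ satisfies (F1)--(F3).

\begin{theorem}\label{t:stab}
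Suppose that $p=d'(c)$ exists and that $d(c\pm\delta)>d(c)\pm\delta p$ for all small $\delta>0$. Then $\G_c$ is stable.
\end{theorem}

\begin{proof}
Otherwise there are a small $\ep>0$, solutions $u_n$ and times $t_n$ with
\[
\operatorname{dist}(u_n(0),\G_c)\to0,\qquad \operatorname{dist}(u_n(t_n),\G_c)=\ep.
\]
By Lemma \ref{l:d}, $P(u_n)\to p<0$, $E_c(u_n)\to d(c)$ and $B_c(u_n(0))\to0$.

Fix a small $\delta$. For large $n$ the conserved quantities $E_{c\pm\delta}(u_n)$ are less than $d(c\pm\delta)$. Also $u_n(t)\not\equiv1$, because $P(u_n)\neq0$. By \eqref{dc}, $B_{c\pm\delta}(u_n(t))$ never vanishes. At $t=0$ it tends to $\pm\delta p$. Hence $B_{c+\delta}<0<B_{c-\delta}$ along the solution, that is, $|B_c(u_n(t))|<\delta|P(u_n)|$.

Since $\delta$ is arbitrary, $B_c(u_n(t_n))\to0$ and $A(u_n(t_n))\to d(c)$. For small $\ep$, $\mathcal D(u_n(t_n))$ is bounded above and away from zero. By (M2), a subsequence of translates converges to $U(x_1,x_\perp/\sigma)$ with $U\in\G_c$. The momentum of this limit is both $p$ and $\sigma^2p$. So $\sigma=1$, which is a contradiction.
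\end{proof}

\begin{proposition}\label{p:inst}
Let $U\in\G_c$ be symmetric. Suppose that a symmetric $v\in C_c^\infty$ satisfies $q(v)<0$ and $\ip{i\p_1U}{v}=0$. Then $U$ is orbitally unstable. More precisely, for small $s\ne0$ the solution with data $U+sv$ leaves a fixed neighborhood of the orbit within time $C/|s|$.
\end{proposition}

\begin{proof}
By symmetry, $\ip{iv}{\p_kU}=0$ for $k=1,2,3$. Choose $\zeta_j\in C_c^\infty$ with $\ip{\zeta_j}{\p_kU}=\delta_{jk}$. For $u$ near $U$ there is a unique
\[
Y(u)=v+\sum_j\gamma_j(u)\,i\zeta_j\quad\text{with}\quad\ip{iY(u)}{\p_ku}=0,\quad k=1,2,3.
\]
It depends continuously on $u$. Moreover $Y(U)=v$ and $P'(u)Y(u)=0$.

By \eqref{cons}, $B_c'(U)v\ne0$. We can therefore choose $\kappa,\lambda_0>0$ and a neighborhood $\mathcal N$ of $U$ with two properties for $u\in\mathcal N$. First, for $|\lambda|\le\lambda_0$ the function $u+\lambda Y(u)$ is nonconstant and $\p_\lambda^2E_c(u+\lambda Y(u))\le-2\kappa$. Second, the numbers $B_c(u\pm\lambda_0Y(u))$ have opposite signs. Put $g(u)=E_c'(u)Y(u)$. At a zero $\lambda$ of $B_c(u+\lambda Y(u))$ we get
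\begin{equation}\label{gap}
d(c)\le E_c(u)+\lambda g(u)-\kappa\lambda^2\le E_c(u)+\frac{g(u)^2}{4\kappa}.
\end{equation}

Let $u(0)=U+sv$, so that $E_c(u(t))\le d(c)-\kappa s^2$. While $u(t)$ stays in a small fixed neighborhood of the orbit, the implicit function theorem gives a translate $\tilde u=u(t,\cdot+\tau(t))\in\mathcal N$ with $\ip{\zeta_j}{\tilde u-U}=0$. The function $\tau$ is $C^1$, since the equation is only tested against functions in $C_c^\infty$. Now
\[
\frac d{dt}\ip{iv}{\tilde u}=\ip{iY(\tilde u)}{\p_t\tilde u}=\ip{iY(\tilde u)}{-iE'(\tilde u)+\dot\tau\cdot\nabla\tilde u}=-g(\tilde u).
\]
By \eqref{gap}, $|g(\tilde u)|\ge2\kappa|s|$, and by continuity its sign is constant. Since $\ip{iv}{\cdot}$ is bounded on $\mathcal N$, the result follows.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main1}]
Take $U=U_{c_0}$ symmetric, and let $y=\p_cU_c|_{c_0}$. Differentiating $E_c'(U_c)=0$ gives
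\begin{equation}\label{slope}
q(y,\cdot)=-P'(U),\qquad q(y)=-\tfrac d{dc}P(U_c)\big|_{c_0}.
\end{equation}
These identities persist when $y$ is averaged over rotations about the axis, so we may take $y$ symmetric.

Suppose the slope is negative. Then $q(y)>0$, and
\[
v=\p_rU-\frac{q(\p_rU,y)}{q(y)}\,y
\]
satisfies $q(v)<0$ and $P'(U)v=0$. By density there is a symmetric $v\in C_c^\infty$ with the same two properties. Proposition \ref{p:inst} applies.

In the second case, $d(c)=E_c(U_c)$, so $d'(c)=P(U_c)$ and $d''(c_0)>0$. Theorem \ref{t:stab} applies. An isolated orbit is at positive distance from the rest of $\G_{c_0}$. It is therefore stable, because solutions are continuous in time.
\end{proof}

\subsection{Analytic families of ground states}

From now on the equation is (GP). Let $\Sigma$ be the set of speeds $c$ for which some element of $\G_c$ lies on no analytic family of ground states defined near $c$.

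\begin{theorem}\label{t:an}
The set $\Sigma$ has no accumulation point in $(0,\sqrt2)$.
\end{theorem}

\begin{proof}
Fix $c_0$ and $U\in\G_{c_0}$. The functional is a polynomial with Fredholm Hessian, so the Lyapunov--Schmidt reduction is analytic (compare \cite{BT}). It gives an analytic map $u(c,z)$, defined for $c$ near $c_0$ and $z$ near $0$ in $\ker L$. The traveling waves near $U$ are exactly the $u(c,z)$ with $\nabla_zf(c,z)=0$, where $f(c,z)=E_c(u(c,z))$. Restrict $z$ to a small closed ball, on which all $u(c,z)$ are nonconstant.

By Lemma \ref{l:d}(iii), there are finitely many such charts $(u_j,f_j)$ and a compact interval $I$ around $c_0$ such that every ground state with speed in $I$ has a translate in one of the charts. Every nonconstant wave has action at least $d(c)$, by \eqref{poh}. Hence, on $I$,
\[
d(c)=\min\{f_j(c,z):\ \nabla_zf_j(c,z)=0\},
\]
where the minimum is over $j$ and $z$. So the bounded sets
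\[
Z_j=\{(c,z):\ c\in I,\ \nabla_zf_j(c,z)=0,\ f_j(c,z)=d(c)\},
\]
which parametrize the ground states, are definable in the o-minimal structure $\R_{\rm an}$.

By analytic cell decomposition \cite{vdDM}, each $Z_j$ is a finite union of analytic cells. Such a cell is built over a point or an open interval of the $c$-axis by adding one coordinate at a time. The new coordinate either equals an analytic function of the previous ones, or ranges between two such functions. Over an interval, we obtain an analytic section through any given point of the cell by keeping each coordinate of the second kind at a fixed convex combination of its two bounds. Therefore $\Sigma\cap I$ is contained in the finite set of points that are bases of cells.
\end{proof}

If $c\notin\Sigma$, then $d$ is analytic near $c$, and all ground states have momentum $p(c)=d'(c)$ by Lemma \ref{l:d}(ii). Main Theorem \ref{main1} now gives Main Theorem \ref{main2}(c).

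\section{Orbital stability of slow vortex rings}\label{s:slow}

We consider a sequence $c=c_n\to0$ and symmetric ground states $U=U_n$. We pass to subsequences freely and omit $n$. Symmetric functions are regarded as functions of $y=(x_1,r)$ in the half-plane $\Pi=\{r\ge0\}$, so that $dx=2\pi r\,dy$. Discs in this plane are written $D_s(y)$. Put
\[
\ell=|\log c|,\qquad R=\ell/c,\qquad Q=-P,\qquad e=\tfrac12|\nabla U|^2+\tfrac14\eta^2.
\]
By \eqref{poh},
\begin{equation}\label{poh2}
E=2K=2A+2W,\qquad cQ=K+W=A+2W.
\end{equation}
For a symmetric Lipschitz function $u$ that decays like $U$, let $\mathcal Ju=\ip{i\p_1u}{\p_ru}$. Integration by parts gives
\begin{equation}\label{jac}
\begin{gathered}
Q_1[u](\rho):=-\frac12\int_\R\ip{i\p_1u}{u-1}(x_1,\rho)\,dx_1=\int_{r>\rho}\mathcal Ju\,dy,\\
Q(u)=\pi\int_\Pi r^2\mathcal Ju\,dy.
\end{gathered}
\end{equation}

\subsection{Ground states are single rings}

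\begin{lemma}\label{l:upper}
$d(c)\le(\pi^2+o(1))R\ell$.
\end{lemma}

\begin{proof}
Identify $y$ with $x_1+ir$. Fix a smooth map $\Theta:\Pi\setminus\{i\}\to\mathbb S^1$ that equals $(y-i)/|y-i|$ near $i$ and equals $1$ outside a bounded set. For $u=\min\{1,|y-iS|\}\,\Theta(y/S)$ we have
\[
A(u),\,K(u)=\pi^2S\log S+O(S),\quad W(u)=O(S),\quad Q(u)=\pi^2S^2+O(1).
\]
If $S=(1+\delta)R$ with $\delta>0$ fixed, then $B_c(u)<0$ for small $c$. Apply Lemma \ref{l:d}(i) and let $\delta\to0$.
\end{proof}

\begin{lemma}\label{l:bad}
Assume $E(U)\le CR\ell$. Then $W=o(E)$. Moreover, fix $\delta\in(0,1/8)$ and let $y_1,\dots,y_N$ be a maximal $1$-separated subset of $\{e\ge\delta\}\subset\Pi$, with radial coordinates $r_j$. Then
\[
1\le N\le C_\delta,\qquad R/C_\delta\le r_j\le C_\delta R.
\]
For each fixed $M\ge1$, the set $\Omega=\bigcup_jD_M(y_j)$ satisfies
\begin{equation}\label{lower}
\pi\ell\int_\Omega r\eta^2\,dy\le(1+o(1))E.
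\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1. Energy near the axis.} Define
\[
a(r)=\int_\R|\p_rU|^2dx_1,\qquad b(r)=\int_\R\big(\tfrac12|\p_1U|^2+\tfrac14\eta^2\big)dx_1,
\]
and let $Q_1=Q_1[U]$ and $\mathcal E(\rho)=\int_{r<\rho}re\,dy$. Multiplying \eqref{tw} by $\p_rU$ and integrating in $x_1$ gives $(b-cQ_1)'=a'/2+a/r$. Hence
\[
b(r)+\int_r^\infty\frac{a(s)}s\,ds=\frac{a(r)}2+cQ_1(r).
\]
We claim that for any constant $H\ge0$,
\begin{equation}\label{impl}
Q_1\le\frac b{2c}+H\ \text{ on }[0,\infty)\quad\Longrightarrow\quad\mathcal E(\rho)\le3cH\rho^2\ \text{ for all }\rho.
\end{equation}
Indeed, since $a(0)=0$, the identity at $r=0$ gives $\int_0^\infty a/s\,ds\le cH$. So $\int_0^\rho sa\,ds\le cH\rho^2$. At a general $r$ the identity gives $b\le a+2cH$. These two bounds prove \eqref{impl}.

Let $T=\int_\Pi e\,dy$. By \eqref{jac}, $Q_1\le T$, so $\mathcal E(\rho)\le3cT\rho^2$. Integration by parts then gives $\int_{r<\rho}e\,dy\le6cT\rho$. Taking $\rho=1/(12c)$, we find
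\[
T\le2\int_{r>1/(12c)}e\,dy\le CcE\le C\ell^2.
\]
Since $e$ is uniformly Lipschitz, $N\le C_\delta T$ and $\mathcal E(r_j+1)\ge(r_j+1)/C_\delta$. Therefore
\begin{equation}\label{crude}
N\le C_\delta\ell^2,\qquad r_j\ge(C_\delta c\ell^2)^{-1}.
\end{equation}

\textbf{Step 2. A lower bound.} In the variable $y$ the equation is
\[
\Delta_yU+\eta U=ic\p_1U-r^{-1}\p_rU.
\]
Multiply it by $(y-y_0)\cdot\nabla U$ and integrate over a disc $D_s=D_s(y_0)$ in the open half-plane. This gives
\begin{equation}\label{disc}
\frac12\int_{D_s}\eta^2\,dy\le s\int_{\p D_s}e+2s\sup_{D_s}\Big(c+\frac1r\Big)\int_{D_s}e\,dy.
\end{equation}

We use the ball growth procedure of Jerrard and Sandier \cite[Chapter 4]{SS}. It produces finite unions $\mathcal B(t)$ of disjoint discs, increasing in $t\ge0$, that contain $\Omega$ and have total radius $e^tMN$. Apart from finitely many merging times, each disc keeps its center and its radius satisfies $\dot s=s$. Stop at the time $t_*$ when the total radius is $c^{-1}\ell^{-4}$. By \eqref{crude}, $t_*=(1+o(1))\ell$. Also by \eqref{crude}, $r$ varies by a factor $1+O(\ell^{-2})$ on each disc, and the coefficient of the last integral in \eqref{disc} is $O(\ell^{-2})$.

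Let $D$ be a final disc. Summing \eqref{disc} over the discs of $\mathcal B(t)$ inside $D$ gives
\[
\frac12\int_{\Omega\cap D}\eta^2\le\frac d{dt}\int_{\mathcal B(t)\cap D}e+O(\ell^{-2})\int_De.
\]
Integrating over $[0,t_*]$, we obtain
\[
\frac\ell2\int_{\Omega\cap D}r\eta^2\,dy\le(1+o(1))\int_Dre\,dy,
\]
uniformly in $D$. The sum over $D$ is \eqref{lower}.

Next, $\int_{D_{1/2}(y_j)}\eta^2\ge1/C_\delta$. Otherwise a limit of $U(y_j+\cdot)$ would be harmonic and of modulus one on $D_{1/2}(0)$. It would then be constant, contrary to $e(y_j)\ge\delta$. Summing only over the final discs that contain a point $y_j$ with $r_j\le\rho$, we get
\begin{equation}\label{count}
\ell\sum_{r_j\le\rho}r_j\le C_\delta\,\mathcal E(2\rho),\qquad0<\rho\le\infty.
\end{equation}

\textbf{Step 3. Counting.} Let $\tilde U=U/\max\{|U|,1/2\}$. Since
\[
|\ip{i\p_1\tilde U}{\tilde U}-\ip{i\p_1U}{U}|\le C|\eta||\p_1U|,
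\]
we have
\begin{equation}\label{trunc}
|Q_1-Q_1[\tilde U]|\le Cb.
\end{equation}
The function $\mathcal J\tilde U$ is bounded and supported in $\{|U|\le1/2\}\subset\bigcup D_1(y_j)$. Thus $Q_1\le Cb+CN$, and \eqref{impl} gives $\mathcal E(\rho)\le CcN\rho^2$. In particular $N\ge1$.

By \eqref{count}, at most $C_\delta N\rho/R$ of the $r_j$ lie in $(\rho/2,\rho]$. Summing over dyadic intervals,
\begin{equation}\label{dyadic}
\#\{j:r_j\le\rho\}\le C_\delta N\rho/R.
\end{equation}
So at least half of the $r_j$ exceed $R/(2C_\delta)$. On the other hand, \eqref{count} gives $\sum r_j\le C_\delta E/\ell\le C_\delta R$. Hence $N$ and $r_j/R$ are bounded. Now \eqref{dyadic} bounds every $r_j/R$ from below.

\textbf{Step 4. The potential energy.} From \eqref{tw},
\[
(-\Delta+2)\eta=2\eta^2+2|\nabla U|^2+2c\ip{i\p_1U}{U},
\]
so $W\le C\int e^2dx+Cc^2E$. The volume of $\{e\ge\delta\}$ in $\R^3$ is at most $C\sum r_j\le C_\delta E/\ell$. Thus $W\le(C\delta+C_\delta/\ell+Cc^2)E$ for every $\delta$, and $W=o(E)$.
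\end{proof}

We recall two results on the planar equation $\Delta u+(1-|u|^2)u=0$. If $\int(1-|u|^2)^2$ is finite, then it equals $2\pi n^2$, where $n$ is the degree of $u$ at infinity \cite{BMR}. If moreover $n=1$, then up to a translation and a constant phase $u$ is the radial vortex $\Phi(y)=f_0(|y|)y/|y|$ \cite{Mi}. Below, $\Phi$ may include a constant phase.

\begin{proposition}\label{p:ring}
For any sequence of ground states with $c\to0$, we have $E\sim2\pi^2R\ell$ and $Q\sim\pi^2R^2$. Along a subsequence there are points $y_*\in\Pi$ with radial coordinate $(1+o(1))R$ such that $U(y_*+\cdot)\to\Phi$ in $C^\infty_{\rm loc}(\R^2)$ and
\begin{equation}\label{far}
\lim_{M\to\infty}\ \limsup_{n\to\infty}\ \sup_{\Pi\setminus D_M(y_*)}e=0.
\end{equation}
\end{proposition}

\begin{proof}
We first bound the energy, using an averaging argument as in \cite{CM14}. Since $d$ is positive and decreasing, there is $c'\in(c,2c)$ at which $d$ is differentiable and $-d'(c')\le d(c)/c$. For $U'\in\G_{c'}$, Lemma \ref{l:d}(ii) and \eqref{poh2} give $E(U')\le2c'Q(U')\le4d(c)$. By Lemmas \ref{l:upper} and \ref{l:bad}, $W(U')=o(K(U'))$. By (M3) and \eqref{poh2},
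\[
\frac{KW}{(K+W)^2}(U)\le4\,\frac{KW}{(K+W)^2}(U')\to0.
\]
As $W\le K$, this means $W(U)=o(K(U))$. Therefore
\[
E=(2+o(1))d(c),\qquad cQ=(\tfrac12+o(1))E.
\]
We may assume that $E/(2\pi^2R\ell)\to\lambda\le1$, and Lemma \ref{l:bad} applies to $U$.

Fix $\delta$. Group the points $y_j$ into clusters, so that distances stay bounded within a cluster and diverge between clusters. On the $k$th cluster $r/R\to\rho_k>0$. Around it, $U$ converges to an entire solution of the planar equation which is not a constant of modulus one. By \eqref{lower} and \cite{BMR}, this solution has a degree $n_k\neq0$, and
\[
\sum_kn_k^2\rho_k\le\lambda\le1.
\]
The integral of $\mathcal J\tilde U$ around the cluster tends to $\pi n_k$. So \eqref{jac} and \eqref{trunc} give $Q/R^2\to\pi^2\sum n_k\rho_k^2$. But $Q/R^2=cQ/(R\ell)\to\pi^2\lambda$. Thus
\[
\sum_kn_k^2\rho_k\le\lambda=\sum_kn_k\rho_k^2,\qquad0<\rho_k\le1.
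\]
Each term satisfies $n_k\rho_k^2\le n_k^2\rho_k$, with equality only if $n_k=\rho_k=1$. Hence all $n_k=\rho_k=1$, there is exactly one cluster, and $\lambda=1$. By \cite{Mi} the limit is a radial vortex, and we center $y_*$ on it. If \eqref{far} failed, some $\delta$ would give two clusters along a subsequence.
\end{proof}

\subsection{Coercivity of the second variation}

All discs are now centered at $y_*$. By \eqref{far}, we can fix $M$ so large that, for large $n$, $|U|\ge1/2$ outside $D_M$ and the expression \eqref{polar} is there at least $\frac12(|h|^2+|\nabla h|^2+|\nabla G|^2)$. Let $\zeta\in C_c^\infty(D_{2M})$ be radial about $y_*$ and equal to $1$ on $D_M$.

Let $\hat X=X_1^s\oplus\R\,iU$. Extend $q$, $P'(U)$ and $A'(U)$ to $\hat X$ by ignoring the second component. For $\phi\in\hat X$ put
\begin{equation}\label{split}
G=(1-\zeta)\frac{\ip{iU}{\phi}}{|U|^2},\qquad h=\phi-iGU,
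\end{equation}
and
\[
\|\phi\|_*^2=\int_{\R^3}|h|^2+|\nabla h|^2+|\nabla G|^2.
\]
By the decay of $U$ and Hardy's inequality, $h\in H^1$ and $G\in\dot H^1+\R$. Formulas \eqref{dens} and \eqref{first} hold on $\hat X$, because they involve $G$ only through $\nabla G$. In particular,
\begin{equation}\label{firstb}
|P'(U)\phi|+|A'(U)\phi|\le C\sqrt E\,\|\phi\|_*.
\end{equation}
Outside $D_{2M}$ the function $h$ is a real multiple of $U$, so \eqref{polar} applies there.

Fix $Z_0,Z_1,Z_2\in C_c^\infty(D_M(0))$ dual to $i\Phi,\p_1\Phi,\p_2\Phi$ in $L^2(\R^2)$. Consider the conditions
\begin{equation}\label{orth}
\int\ip{\phi(y_*+y)}{Z_k(y)}\,dy=0,\qquad k=0,1,2.
\end{equation}

\begin{lemma}\label{l:coer}
There is $\gamma>0$ such that, for large $n$, $q(\phi)\ge\gamma\|\phi\|_*^2$ for all $\phi\in\hat X$ satisfying \eqref{orth}.
\end{lemma}

\begin{proof}
Otherwise there are such $\phi_n$ with $\|\phi_n\|_*^2=2\pi R$ and $q(\phi_n)\le o(R)$. Move $y_*$ to the origin, so that $dx/(2\pi R)$ converges locally to $dy$. Since $G_n=0$ on $D_M$, we may assume that $(h_n,G_n)\rightharpoonup(h,G)$ in $H^1_{\rm loc}(\R^2)$, with $h\in H^1$ and $\nabla G\in L^2$. The limit is related to $\phi=h+iG\Phi$ by \eqref{split}.

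On $D_{2M}$, the first term of \eqref{dens} is weakly lower semicontinuous. The other terms converge, since each contains an undifferentiated factor $h_n$. Outside $D_{2M}$ the density is a nonnegative quadratic form. Hence $q_\Phi(\phi)\le0$, where $q_\Phi$ is the integral over $\R^2$ of \eqref{dens} with $U=\Phi$ and $c=0$.

By \cite[Theorem 1.1]{dPFK}, the form
\[
\int_{\R^2}|\nabla\phi|^2-(1-|\Phi|^2)|\phi|^2+2\ip\Phi\phi^2
\]
is nonnegative on the space $\mathcal H$ where its three terms are integrable. It vanishes only on $\operatorname{span}\{\p_1\Phi,\p_2\Phi\}$. It agrees with $q_\Phi$ on $C_c^\infty$, and hence on $\mathcal H$ by density.

Our $\phi$ need not belong to $\mathcal H$. Write $\phi=\phi_0+i\beta(|y|)\Phi$, where $\beta$ is the mean of $\operatorname{Im}(\phi/\Phi)$ on circles. Poincar\'e's inequality on circles and the bound $1-|\Phi|^2+|\nabla\Phi|^2\le C|y|^{-2}$ give $\phi_0\in\mathcal H$. The two summands are $q_\Phi$-orthogonal, by the rotation and reflection symmetries of $\Phi$. Thus
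\[
0\ge q_\Phi(\phi)=q_\Phi(\phi_0)+\int|\Phi|^2|\nabla\beta|^2.
\]
It follows that $\phi\in\operatorname{span}\{i\Phi,\p_1\Phi,\p_2\Phi\}$, and \eqref{orth} gives $\phi=0$.

Consequently $h_n,G_n\to0$ in $L^2_{\rm loc}$, and the lower order terms on $D_{2M}$ tend to zero. The remaining terms are nonnegative, so they tend to zero too. On $D_{2M}$ this gives $\phi_n\to0$ in $H^1$, and hence $h_n,G_n\to0$ in $H^1$. Outside $D_{2M}$ we use the pointwise lower bound on $\mathfrak q$. Together these give $\|\phi_n\|_*^2=o(R)$, a contradiction.
\end{proof}

\subsection{Non-degeneracy, uniqueness and stability}

\begin{proposition}\label{p:ndg}
For small $c$, every symmetric $U\in\G_c$ satisfies \eqref{ndg}, and
\begin{equation}\label{pos}
q(\phi)>0\quad\text{for all }\phi\in X_1^s\setminus\R\,\p_1U\text{ with }P'(U)\phi=0.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to argue along a sequence as above. The function $\Lambda U=r\p_rU$ belongs to $H^1$. Differentiation along the dilations $U(x_1,\sigma x_\perp)$ gives
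\[
L\Lambda U=2A'(U),\qquad A'(U)\Lambda U=0,\qquad P'(U)\Lambda U=2Q.
\]
Near $y_*$, the functions $iU$, $\p_1U$ and $R^{-1}\Lambda U$ converge to $i\Phi$, $\p_1\Phi$ and $\p_2\Phi$. So any $\phi\in X_1^s$ can be written as
\[
\phi=t_0\,iU+t_1\p_1U+t\Lambda U+\phi',
\]
with $\phi'\in\hat X$ satisfying \eqref{orth}. If $P'(U)\phi=0$, then \eqref{firstb} gives $|t|\le C\sqrt E\|\phi'\|_*/Q$. Therefore
\[
q(\phi)=q(\phi')+4tA'(U)\phi'\ge(\gamma-CE/Q)\|\phi'\|_*^2.
\]
By \eqref{poh2}, $E/Q\le2c$. So $q(\phi)\le0$ forces $\phi'=0$ and $t=0$. Then $t_0=0$, because $iU\notin X_1$. This proves \eqref{pos}.

Let $\phi\in\ker L\cap X_1^s$. If $P'(U)\phi\ne0$, adding a multiple of $\phi$ to $\p_rU$ would give a negative direction in $\ker P'(U)$, contrary to \eqref{pos}. So $P'(U)\phi=0$, and \eqref{pos} gives $\phi\in\R\,\p_1U$. Lemma \ref{l:modes} completes the proof.
\end{proof}

\begin{proposition}\label{p:uniq}
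For small $c$, the set $\G_c$ is a single orbit.
\end{proposition}

\begin{proof}
Let $U,U'\in\G_c$ be symmetric, with $c\to0$, and apply Proposition \ref{p:ring} to both. For $a\in\R$ and $\sigma>0$, the function $u=U'(x_1+a,\sigma r)$ satisfies
\begin{equation}\label{same}
E_c(u)=A(U')+\sigma^{-2}B_c(U')=d(c)=E_c(U).
\end{equation}
The two ring radii are both $(1+o(1))R$. So we can choose $a$, $\sigma\to1$ and $\alpha\in\R$ such that $\tilde u=e^{i\alpha}u$ also satisfies \eqref{far} and $\tilde u(y_*+\cdot)\to\Phi$.

The derivatives of $\tilde u$ with respect to $\alpha$, $a$ and $R\sigma$ converge locally to $i\Phi$, $\p_1\Phi$ and $\p_2\Phi$. The second derivatives are locally bounded. By the inverse function theorem, a change of size $o(1)$ in these three parameters makes $\tilde u-U$ satisfy \eqref{orth}.

We claim that $\tilde u=e^{iG}(U+h)$, where $(h,G)$ comes from some $\phi\in\hat X$ by \eqref{split}. At each point, the map $\phi\mapsto e^{iG}(U+h)-U$ is smooth and tangent to the identity at $0$. On $D_M$ it is the identity. Since $\tilde u-U\to0$ in $C^1(D_{3M})$, we can invert it on $D_{3M}$. Outside $D_{2M}$, the claim says that $G$ is an argument of $\tilde u/U$ and $h=(|\tilde u|-|U|)U/|U|$. The argument continues to all of $\Pi\setminus D_{2M}$, because $\tilde u/U$ does not vanish there and has degree zero on $\p D_{2M}$. By the decay of the two waves, $G-G_\infty\in\dot H^1$ for a constant $G_\infty$, and $\phi\in\hat X$. This proves the claim. It also shows that $u=e^{i(G-G_\infty)}(U+h)$.

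Local convergence and \eqref{far} give $\|h\|_\infty+\|\nabla G\|_\infty\to0$. Expand \eqref{gauge}. The linear terms vanish, and the cubic and quartic terms are $o(1)\|\phi\|_*^2$. By \eqref{same} and Lemma \ref{l:coer},
\[
0=\tfrac12q(\phi)+o(1)\|\phi\|_*^2\ge\big(\tfrac\gamma2-o(1)\big)\|\phi\|_*^2.
\]
Thus $\phi=0$ and $u=U$. Comparing the equations for $U$ and $U'$ gives $(\sigma^2-1)\Delta_\perp U=0$, so $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main2}(a)]
Choose $c_1$ so that both propositions hold for $c<c_1$. The Hessian is invertible on a complement of the translation modes. By the analytic implicit function theorem, the nearby critical points of the action on the corresponding slice form an analytic curve, parametrized by the speed. By Lemma \ref{l:d}(iii) and uniqueness, the ground states of nearby speeds have translates on this curve. Hence $\Sigma\cap(0,c_1)=\emptyset$.

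Let $y$ be symmetric and as in \eqref{slope}, and suppose that $q(y)\ge0$. If $q(y)=0$, then $P'(U)y=0$, and \eqref{pos} gives $y\in\R\,\p_1U$. This is impossible, since $Ly=-P'(U)\ne0$. If $q(y)>0$, then $X_1^s=\R y\oplus\ker P'(U)$ is a $q$-orthogonal splitting. Then $q\ge0$ on $X_1^s$, contrary to $q(\p_rU)<0$. Thus $\frac d{dc}P(U_c)>0$, and Main Theorem \ref{main1} gives orbital stability.
\end{proof}

\section{Instability near the speed of sound}\label{s:fast}

\subsection{A criterion for linear instability}

The linearized equation is $\p_t\phi=JL\phi$, where $J$ is multiplication by $-i$. With its maximal domain, $J$ is an anti-self-dual operator from $(X_1^s)^*$ to $X_1^s$. Since $L$ is a compact perturbation of a coercive operator, the results of Lin and Zeng \cite{LZ} apply. They give an exponential trichotomy for $e^{tJL}$, with polynomial growth on the center space, and the formula
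\begin{equation}\label{index}
k_r+2k_c+2k_i^{\le0}+k_0^{\le0}=n^-(L)=1.
\end{equation}
Here $k_r$ counts positive eigenvalues, and $k_c$ counts eigenvalues in the open first quadrant. The number $k_i^{\le0}$ is a nonnegative integer. Finally, $k_0^{\le0}$ is the number of nonpositive directions of $q$ on the generalized kernel of $JL$ modulo $\ker L$.

\begin{proposition}\label{p:lin}
Let $U\in\G_c$ be symmetric. Suppose that a symmetric $v\in C_c^\infty$ satisfies
\begin{equation}\label{good}
q(v)<0,\qquad\ip{iv}{\phi}=0\quad\text{for all }\phi\in\ker L\cap X_1^s.
\end{equation}
Then $k_r=1$ and $k_c=0$. In particular $JL$ has a positive eigenvalue.
\end{proposition}

\begin{proof}
Since the index is one, any $f$ with $q(f,v)=0$ satisfies $q(f)>0$ or lies in $\ker L$. This applies whenever $JLf=\phi\in\ker L$, because then $q(f,v)=\ip{i\phi}{v}=0$. If in addition $f=JLf'$, then $q(f)=-q(f',\phi)=0$, so $f\in\ker L$. Thus the generalized kernel is $\ker(JL)^2$, and $q$ is positive on it modulo $\ker L$. Hence $k_0^{\le0}=0$, and \eqref{index} gives the result.
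\end{proof}

\subsection{The transonic limit}

Let $c=c_n\to\sqrt2$, and let $U=U_n\in\G_c$ be symmetric. Put $\ep=\sqrt{2-c^2}$ and $z=(\ep x_1,\ep^2x_\perp)$. By \cite[Theorem 6]{CM14}, for large $n$,
\[
U=\varrho e^{i\theta},\qquad\varrho=1+\ep^2a_n(z)\ge\tfrac12,\qquad\theta=\ep\varphi_n(z).
\]
Moreover, along a subsequence and after translations,
\begin{equation}\label{conv}
a_n\to-w,\qquad\p_{z_1}\varphi_n\to-\sqrt2\,w\qquad\text{in }W^{1,p},\quad1<p<\infty,
\end{equation}
where $w$ is a least action solution of the KP-I solitary wave equation
\begin{equation}\label{kp}
w-\p_1^2w+2\Delta_\perp\p_1^{-2}w=6w^2.
\end{equation}
The translations in $z_\perp$ are bounded, since otherwise $w\in L^2\setminus\{0\}$ would be constant in one direction. We may therefore omit them, and then $w$ is symmetric.

Let $\mathcal Y$ be the completion of the real symmetric test functions in the norm $\|\nabla\beta\|_2+\|\p_1^2\beta\|_2$. On $\mathcal Y$ define
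\[
q_\infty(\beta)=\int\tfrac12(\p_1^2\beta)^2+\tfrac12(1-12w)(\p_1\beta)^2+|\nabla_\perp\beta|^2\,dz.
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{l:kp}
The kernel of $q_\infty$ is finite-dimensional. There is a real symmetric $b_0\in C_c^\infty$ such that $q_\infty(b_0)<0$ and $\int b_0\,\p_1\beta=0$ for all $\beta\in\ker q_\infty$.
\end{lemma}

\begin{proposition}\label{p:fast}
For $c$ close to $\sqrt2$, every symmetric $U\in\G_c$ admits a symmetric $v\in C_c^\infty$ satisfying \eqref{good}.
\end{proposition}

\begin{proof}
It suffices to argue along a sequence as above.

\textbf{Step 1. The rescaled form.} Equation \eqref{tw} gives
\[
\Delta\theta=\operatorname{div}\big(\eta(\nabla\theta-\tfrac c2e_1)\big).
\]
Since $\nabla\theta$ is bounded, the Calder\'on--Zygmund inequality and \eqref{conv} give
\[
\|\nabla_x\theta\|_{L^9(dx)}\le C\|\eta\|_{L^9(dx)}\le C\ep^{13/9}.
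\]
Interpolating with the uniform bound on $\nabla_x^2\theta$, we get $\|\nabla_x\theta\|_\infty\le C\ep^{13/12}=o(\ep)$.

Write $\phi\in X_1^s$ as $\phi=(\ep^2\alpha(z)+i\ep\varrho\beta(z))e^{i\theta}$, with real $\alpha\in H^1$ and $\beta\in\dot H^1$. By \eqref{polar},
\[
\ep^{-1}q(\phi)=\|\phi\|_n^2+\int V_n\alpha^2\,dz,
\]
where
\begin{align*}
\|\phi\|_n^2=\int&\alpha^2+(\p_1\alpha)^2+\ep^2|\nabla_\perp\alpha|^2+\ep^{-2}\big(\varrho\p_1\beta-(c-2\p_{x_1}\theta)\alpha\big)^2\\
&+|\varrho\nabla_\perp\beta+2\ep^{-1}\alpha\nabla_{x_\perp}\theta|^2\,dz.
\end{align*}
By \eqref{conv} and the bound on $\nabla_x\theta$,
\[
V_n=3\ep^{-2}\big(\varrho^2-1+c\p_{x_1}\theta-|\nabla_x\theta|^2\big)\to-12w\quad\text{uniformly}.
\]

For a real symmetric $b\in C_c^\infty$, let $T_nb\in C_c^\infty$ be the perturbation with
\[
\beta=b,\qquad\alpha=\alpha_n^b:=\frac{\varrho\,\p_1b}{c-2\p_{x_1}\theta}.
\]
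This choice makes the term with the factor $\ep^{-2}$ vanish. By \eqref{conv}, $\alpha_n^b\to\p_1b/\sqrt2$ in $H^1$. So $\ep^{-1}q(T_nb)\to q_\infty(b)$.

\textbf{Step 2. Limits of kernel elements.} Let $\mathcal K_n=\ker L\cap X_1^s$, and take $\phi_n\in\mathcal K_n$ with $\|\phi_n\|_n=1$. Then $\alpha_n$, $\p_1\alpha_n$ and $\nabla\beta_n$ are bounded in $L^2$, and $\sqrt2\alpha_n-\p_1\beta_n\to0$ in $L^2$. Along a subsequence, $\beta_n\rightharpoonup\beta\in\mathcal Y$ in $\dot H^1$ and $\alpha_n\rightharpoonup\p_1\beta/\sqrt2$ in $L^2$.

The bound on $\p_1\alpha_n$ controls the frequencies $|\xi_1|>M$. The bound on $\nabla_\perp\beta_n$ controls the frequencies with $|\xi_1|\le M$ and $|\xi_\perp|>M^2$. On both regions $\int|\hat\alpha_n|^2\le CM^{-2}+o(1)$. Hence $\alpha_n$ converges strongly in $L^2_{\rm loc}$. Since $\int V_n\alpha_n^2=-1$ and $w$ tends to zero at infinity, $\beta\ne0$. Passing to the limit in $q(\phi_n,T_nb)=0$ shows that $\beta\in\ker q_\infty$. Finally,
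\begin{equation}\label{omega}
\omega_n(b,\phi_n):=\ep^2\ip{iT_nb}{\phi_n}=\int\varrho(\alpha_n^b\beta_n-b\alpha_n)\,dz\to-\sqrt2\int b\,\p_1\beta.
\end{equation}

\textbf{Step 3. Correction.} Give $\mathcal K_n$ the norm $\|\cdot\|_n$. By Step 2 and Lemma \ref{l:kp}, the functional $\omega_n(b_0,\cdot)$ tends to zero in $\mathcal K_n^*$.

Choose a finite-dimensional space $Z$ of real symmetric test functions such that no nonzero $\beta\in\ker q_\infty$ has $\int b\,\p_1\beta=0$ for all $b\in Z$. By Step 2, the maps $\mathcal K_n\to Z^*$ defined by $\omega_n$ are bounded below, uniformly for large $n$. Their adjoints are therefore onto, with uniformly bounded right inverses. So there are $b_n\to0$ in $Z$ with $\omega_n(b_0+b_n,\cdot)=0$ on $\mathcal K_n$. The function $v=T_n(b_0+b_n)$ satisfies \eqref{good} for large $n$, since $\ep^{-1}q(v)\to q_\infty(b_0)<0$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main2}(b)]
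Take $v$ from Proposition \ref{p:fast}. Since $\p_1U\in\ker L\cap X_1^s$, Proposition \ref{p:inst} gives orbital instability. Proposition \ref{p:lin} gives a positive eigenvalue, and shows that the trichotomy on $X_1^s$ has one-dimensional stable and unstable spaces. The construction of invariant manifolds in \cite[Lemma 3.2 and Theorem 3.1]{LWZ} uses the non-degeneracy and sign conditions only to obtain such a splitting. It therefore yields the $C^2$ local stable and unstable manifolds described there.
\end{proof}

\begin{remark}
For $c\in(c_2,\sqrt2)\setminus\Sigma$, the vector $y$ in \eqref{slope} is $q$-orthogonal to $v$ and is not in $\ker L$. Hence $q(y)>0$, that is, $p'(c)<0$, as predicted for the upper branch.
\end{remark}

\section{A consequence and future problems}\label{s:last}

Chiron and Mari\c s \cite[Theorem 1.1 and Section 8]{CM17} showed that energy minimizers at large fixed momentum exist and are ground states. Their speeds tend to $0$ as the momentum grows. On $(0,c_1)$ the momentum $P(U_c)$ is strictly increasing, and $P(U_c)\sim-\pi^2c^{-2}\log^2c$ by Proposition \ref{p:ring}. This gives a three-dimensional counterpart of \cite{CP2}.

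\begin{corollary}
For (GP) and all sufficiently negative $p$, the minimizer of $E$ on $\{P=p\}\subset X_0$ is unique up to translation. The speeds of these minimizers fill an interval with left endpoint $0$.
\end{corollary}

Three questions remain. The first is uniqueness and non-degeneracy for $c\ge c_1$. Even isolation of the orbits would turn the stability of $\G_c$ in (c) into stability of each wave. The second is the sign of $p'$ on $[c_1,c_2]$. We have not excluded several changes of sign, or intervals on which $p$ is constant. The third is whether a degenerate ground state with $p'(c)<0$ and $c\le c_2$ has an unstable eigenvalue. Proposition \ref{p:lin} gives a sufficient condition for this.

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{l:kp}]
Let $\mu(\xi)=1+\xi_1^2+2|\xi_\perp|^2/\xi_1^2$. For real $a$ put
\[
\|a\|_\mu^2=(2\pi)^{-3}\int\mu|\hat a|^2,\qquad S(a)=\tfrac12\|a\|_\mu^2-2\int a^3.
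\]
Equation \eqref{kp} is $S'(w)=0$. For $a=\p_1\beta$,
\[
2q_\infty(\beta)=S''(w)(a,a)=\|a\|_\mu^2-12\int wa^2.
\]
The last term is compact, because $\mu\to\infty$ and $w\to0$ at infinity. So the kernel is finite-dimensional.

We use two known facts. The quotient $\int a^3/\|a\|_\mu^3$ attains its maximum \cite{dBS97}, and $|z|^3w$ is bounded \cite{Gr08}. Every solution $a$ has $\|a\|_\mu^2=6\int a^3=6S(a)$. Hence the least action solution $w$ maximizes the quotient. By \eqref{conv}, $w$ is also continuous and belongs to $H^1\cap L^\infty$.

\textbf{Step 1. After a translation, $\hat w>0$ almost everywhere.} Define $w^\sharp$ by $\widehat{w^\sharp}=|\hat w|$. Then $\|w^\sharp\|_\mu=\|w\|_\mu$ and $\int(w^\sharp)^3\ge\int w^3$. The Fourier integrals here converge absolutely, since $w\in H^1$ gives $\hat w\in L^{3/2}$. So $w^\sharp$ is a maximizer with the same norm, and it also solves \eqref{kp}. Thus
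\[
\mu\hat w=6(2\pi)^{-3}\hat w*\hat w,\qquad\mu|\hat w|=6(2\pi)^{-3}|\hat w|*|\hat w|.
\]
Both convolutions are continuous, so $|\hat w*\hat w|=|\hat w|*|\hat w|$ everywhere.

The open set $O=\{|\hat w|*|\hat w|>0\}$ contains $0$, and $\hat w\ne0$ almost everywhere on $O$. Hence $O+O\subset O$, and so $O=\R^3$. The phase $\omega$ of $\hat w*\hat w$ is therefore continuous, and it is also the phase of $\hat w$. Equality in the triangle inequality gives $\omega(\xi+\xi')=\omega(\xi)\omega(\xi')$. So $\omega(\xi)=e^{-iz_0\cdot\xi}$ for some $z_0$. By symmetry, $z_0$ lies on the axis. After translating along the axis, $\hat w>0$ and $w(-z)=w(z)$. Since $w$ is bounded, positivity also gives $\hat w\in L^1$.

\textbf{Step 2. The odd kernel.} Let $a$ be an odd element of $\ker S''(w)$. Write $\hat a=ik\hat w$, with $k$ real and odd. The equations for $a$ and $w$ give $ik=2\widehat{wa}/\widehat{w^2}$, so $k$ is continuous.

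On $\{\xi^1+\xi^2+\xi^3=0\}$ consider the measure
\[
d\nu=(2\pi)^{-6}\hat w(\xi^1)\hat w(\xi^2)\hat w(\xi^3)\,d\xi^1d\xi^2,
\]
which is invariant under permutations. Put $k_j=k(\xi^j)$. The equation for $\hat w$ gives $\|a\|_\mu^2=6\int k_1^2\,d\nu$, while $\int wa^2=-\int k_1k_2\,d\nu$. Therefore
\[
0=S''(w)(a,a)=6\int(k_1^2+2k_1k_2)\,d\nu=2\int(k_1+k_2+k_3)^2\,d\nu.
\]
So $k$ is additive, hence linear. If $a$ is symmetric, it is a multiple of $\p_1w$.

\textbf{Step 3. An even negative direction.} Let $w_\lambda=\lambda^{5/2}w(\lambda z_1,\lambda^2z_\perp)$. This curve is differentiable in $\|\cdot\|_\mu$. To see this, let $\Gamma=\xi_1\p_{\xi_1}+2\xi_\perp\cdot\nabla_{\xi_\perp}$. We have $\hat w=6\mu^{-1}\widehat{w^2}$ and $|\Gamma\mu|\le2\mu$. Also $\Gamma\widehat{w^2}\in L^2$, because $|z|w\nabla w\in L^2$. Hence $\int\mu|\Gamma\hat w|^2<\infty$, as required.

Along the curve, $\int w_\lambda^2$ is constant and
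\[
S(w_\lambda)=\tfrac12\int w^2+\lambda^2I_1-\lambda^{5/2}I_2,\qquad I_1>0.
\]
Criticality at $\lambda=1$ gives $I_2=\frac45I_1$. So the even symmetric function $a=\p_\lambda w_\lambda|_{\lambda=1}$ satisfies
\[
S''(w)(a,a)=2I_1-\tfrac{15}4I_2=-I_1<0,\qquad\int aw=0.
\]
Write $a=\p_1b$ with $b\in\mathcal Y$ odd. By density there is an odd symmetric $b_0\in C_c^\infty$ with $q_\infty(b_0)<0$ and $\int w\,\p_1b_0=0$.

Finally, let $\beta\in\ker q_\infty$. The even part of $\p_1\beta$ is orthogonal to $b_0$ by parity. Its odd part lies in $\ker S''(w)$, so it is a multiple of $\p_1w$ by Step 2. This is orthogonal to $b_0$ as well.
\end{proof}

\end{document}
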